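\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand\Ex{\operatorname{Ex}}
\newcommand\Cl{\operatorname{Cl}}
\newcommand\rk{\operatorname{rk}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\OO{\mathcal O}
\newcommand\VV{\mathcal V}
\newcommand\XX{\mathcal X}
\newcommand\ZZ{\mathcal Z}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\let\sub\subseteq

\title{A pigeonhole principle in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

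\begin{document}

\begin{abstract}
Miyanishi conjectured that an endomorphism of an algebraic variety in
characteristic zero is an automorphism as soon as it is injective outside a
closed subset of codimension at least two. We prove the conjecture for all
varieties. More generally, over any field, a birational endomorphism is an
automorphism if it contracts no divisor, and also if it misses no divisor. The
proof follows the rank of the local class group along orbits over finite
fields. The same method shows that every proper, surjective endomorphism of a
variety is finite, without any projectivity assumption. This last statement
fails for a normal Moishezon threefold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Ax \cite{Ax}, algebraic varieties inherit the pigeonhole
principle from finite sets: an injective endomorphism is bijective. Over an
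algebraically closed field of characteristic zero, it is even an automorphism
\cite{Now}. Injectivity on a dense open subset does not suffice, as one sees
from the map $(x,y)\mapsto(x,xy)$, which contracts a line in the plane.
Miyanishi \cite{Miy} conjectured in 2005 that this is the only kind of failure:
over such a field, an endomorphism that is injective outside a proper closed
subset $Z$ should be an automorphism, provided it is quasi-finite or $Z$ has
codimension at least two. We take up two questions: (i) does this conjecture
hold for every variety? And (ii), in the other direction of the pigeonhole
principle, what does surjectivity imply?

Much is known about (i). Kaliman \cite{Kal} reduced the conjecture to normal
varieties, and proved the codimension two case for affine and for complete
ones. Das \cite{Das} settled the quasi-finite case.\footnote{The preprint
\cite{Das} also announces the codimension two case over $\C$, by an argument
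that would apply equally to a small resolution. The later papers \cite{BD,Sar}
treat that case as open, apart from special classes of varieties.} Other cases
are studied in \cite{As1,As2,BD}. The strongest result so far is due to Sarkar
\cite{Sar}, who proved the conjecture for quasi-projective varieties, together
with its analogue for birational endomorphisms over any field. He descends to a
finitely generated field, over which the class group is finitely generated, and
shows that the rank of $\Cl/\operatorname{Pic}$ detects small contractions. As
he points out, this works whenever through each point of each curve there
passes an effective Cartier divisor not containing the curve. A general variety
has no such supply of Cartier divisors. For instance, if we delete a smooth
point from a complete toric threefold with trivial Picard group \cite{Eik}, we
get a non-complete variety without any non-zero effective Cartier divisor.

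We prove the conjecture with no restriction on the variety, along with a
version in positive characteristic that allows inseparability
(Theorem~\ref{T:miy}). We keep Sarkar's idea of comparing ranks of class
groups, but apply it to the local rings, where no Cartier divisors are needed.
The price is that the local rings at $x$ and at $f(x)$ need not be isomorphic,
so that a change in rank is in itself no contradiction. Here we return to Ax's
passage to finite fields. On a scheme of finite type over $\Z$, the orbit of a
closed point is finite, and so it ends in a cycle. Away from contracted
divisors the rank cannot decrease along an orbit. It is therefore constant on
the cycle, and this turns out to prevent any other point from entering the
cycle. The argument looks at one orbit at a time, and so it gives more than the
conjecture, even for affine varieties: a birational endomorphism of a normal
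variety is an isomorphism over a neighborhood of any invariant closed subset
that avoids the contracted divisors (Corollary~\ref{C:purity}).

As for (ii), we show that a birational endomorphism is an automorphism as soon
as it is surjective in codimension one (Theorem~\ref{T:php}). The last section
deals with endomorphisms of arbitrary degree. It is well known that a
surjective endomorphism of a projective variety, or of a compact K\"ahler
manifold, is finite (see, for instance, \cite[\S2]{Bea}). The usual proof needs
an ample or K\"ahler class to see that a contracted curve is not numerically
trivial. We prove finiteness for every proper, surjective endomorphism of a
variety, and in particular for every surjective endomorphism of a complete
variety (Theorem~\ref{T:finite}); I have not found this in the literature. The
proof uses the existence of affine neighborhoods, and it has to: the statement
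is false for algebraic spaces (Example~\ref{E:moish}).

\subsection*{Notations and conventions}
A \emph{variety} is an integral, separated scheme of finite type over a field
$k$, and its morphisms are $k$-morphisms. An \emph{arithmetic variety} is an
integral, separated scheme of finite type over $\Z$. Schemes of either kind are
excellent and Jacobson, and the dimension and codimension of an irreducible
closed subset add up to the dimension of the whole. Along a dominant morphism,
the dimension drops by the transcendence degree of the extension of function
fields. In particular, a dominant endomorphism induces a finite extension.

The \emph{exceptional locus} $\Ex(f)$ of a morphism $f$ is the set of points
that are not isolated in their fiber. It is closed, and its formation commutes
with base change. We have $\Ex(f)\sub\Ex(h\circ f)$, with equality if $h$ is
finite. A dominant, generically finite morphism $f$ \emph{contracts} a prime
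divisor $D$ if $D\sub\Ex(f)$, or equivalently, if
$\dim\overline{f(D)}<\dim D$.

\emph{Radicial} means universally injective. We call an endomorphism
\emph{generically radicial} if it is radicial on some non-empty open subset. It
is then dominant, and the extension of function fields is purely inseparable.
Birational endomorphisms are generically radicial, and the converse holds in
characteristic zero.

We write $\nu\colon\tilde X\to X$ for the normalization. A dominant
endomorphism $f$ of $X$ lifts to an endomorphism $\tilde f$ of $\tilde X$, and
since $\nu$ is finite and surjective,
\begin{equation}\label{eq:norm}
\Ex(f)=\nu(\Ex(\tilde f)).
\end{equation}
For an Abelian group $G$, we put $G_\Q:=G\otimes\Q$ and $\rk G:=\dim G_\Q$.

\section{Arithmetic varieties}

We need two finiteness properties of arithmetic varieties. The first is
elementary.

\begin{lemma}\label{L:orbit}
Under an endomorphism of an arithmetic variety, the forward orbit of a closed
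point is a finite set of closed points.
\end{lemma}
\begin{proof}
A point is closed if and only if its residue field is finite. The residue field
of $f(x)$ embeds in that of $x$, and a scheme of finite type over $\Z$ has only
finitely many points with residue field of size below a given bound.
\end{proof}

The second is classical. See \cite{Kahn} for the class group, and \cite{Sam}
for the units.

\begin{theorem}\label{T:fg}
If $X$ is a normal arithmetic variety, then its divisor class group $\Cl(X)$
and its unit group $\OO(X)^\times$ are finitely generated.\qed
\end{theorem}

These two groups are related by excision. If $V$ is a dense open subset of a
normal $X$, and $X\setminus V$ contains exactly $s$ prime divisors, then we have
an exact sequence
\begin{equation}\label{eq:exc}
\OO(V)^\times\longrightarrow\Z^s\longrightarrow\Cl(X)\longrightarrow\Cl(V)
\longrightarrow0,
\end{equation}
in which the first map records the orders along these divisors.

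To pass from fields to $\Z$, we use the following standard device.

\begin{lemma}[Spreading out]\label{L:model}
Let $f$ be a dominant endomorphism of a variety $X$ over $k$, and let
$Z_1,\dots,Z_m\sub X$ be closed. There exist a finitely generated subring
$A\sub k$, an arithmetic variety $\XX$ dominating $\Spec A$, a dominant
$A$-endomorphism $F$ of $\XX$, and closed subsets $\ZZ_i\sub\XX$ of the same
codimension as $Z_i$, which yield $X$, $f$, and $Z_i$ after base change to $k$.
Moreover, any finite number of properties of the following kinds that hold for
$(X,f,Z_i)$ can be made to hold for the \emph{model} $(\XX,F,\ZZ_i)$:
\begin{enumerate}
\item[(a)] $X$ is normal;
\item[(b)] the restriction of $f$ to $X\setminus Z_i$ is radicial, or is an open
immersion;
\item[(c)] $f$ is finite over $X\setminus Z_i$;
\item[(d)] an inclusion between two sets obtained from $X$, $\Ex(f)$, and the
$Z_i$ by Boolean operations and by taking images under $f$.
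\end{enumerate}
\end{lemma}
\begin{proof}
Give the $Z_i$ their reduced structure. By \cite[IV, 8.8.2]{EGA}, all the data
come from a scheme $X_0$ over a finitely generated subfield $k_0\sub k$. As
$X\to X_0$ is faithfully flat, $X_0$ is a variety, the descended endomorphism
is dominant, and (a), (b), and (c) descend. Dimensions do not change. The sets
in (d) are constructible and their formation commutes with base change, so (d)
descends too.

Now extend the data over a finitely generated ring $A$ with fraction field
$k_0$. We are free to invert finitely many non-zero elements of $A$. By generic
flatness, we may thus assume that $\XX$ is flat over $A$, whence integral. By
\cite[IV, 8.10.5]{EGA}, we may assume that it is separated and that the required
instances of (b) and (c) hold. The locus where a required instance of (a) or
(d) fails is constructible and misses the generic fiber, so by Chevalley's
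theorem it disappears after inverting one more element. In the same way, we
discard the components of $\ZZ_i$ that miss the generic fiber. The codimension
of $\ZZ_i$ can then be computed on that fiber.
\end{proof}

\section{The local rank}

Let $X$ be a normal arithmetic variety with function field $K$. We identify a
prime divisor with the normalized discrete valuation that it defines on $K$,
and write $\VV(x)$ for the set of prime divisors passing through $x\in X$. By
normality,
\begin{equation}\label{eq:krull}
\OO_{X,x}=\{a\in K\mid v(a)\geq0\text{ for all }v\in\VV(x)\}.
\end{equation}
The class group $\Cl(\OO_{X,x})$ is the free Abelian group on $\VV(x)$ modulo
the elements $\sum_{v\in\VV(x)}v(a)\cdot v$, with $a\in K^\times$. It is a
quotient of $\Cl(X)$, and hence it is finitely generated by
Theorem~\ref{T:fg}.

\begin{definition}
The \emph{local rank} at $x$ is the natural number $r(x):=\rk\Cl(\OO_{X,x})$.
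\end{definition}

To see how this number behaves under birational morphisms, we first recall a
form of Zariski's Main Theorem. This is the place where separatedness is
essential.

\begin{lemma}\label{L:zmt}
Let $g\colon X\to Y$ be a birational morphism of normal arithmetic varieties,
and put $V:=X\setminus\Ex(g)$. Then $g$ maps $V$ isomorphically onto an open
subset $W\sub Y$, and $g^{-1}(W)=V$. A point $x$ lies in $V$ if and only if
$\OO_{X,x}=\OO_{Y,g(x)}$.
\end{lemma}
\begin{proof}
The restriction of $g$ to $V$ is separated, quasi-finite, and birational, with
normal target, and so it is an open immersion \cite[III, 4.4.9]{EGA}. Its
inverse is a section of the separated morphism $g^{-1}(W)\to W$. Hence $V$ is
closed in $g^{-1}(W)$, and being dense, it is all of it. One direction of the
last assertion is now clear. Conversely, if the two local rings are equal, then
the local ring of the fiber at $x$ is the residue field of $g(x)$, so that $x$
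is isolated in its fiber.
\end{proof}

The next result is a local counterpart of \cite[Lemma 2.2]{Sar}. When $r(y)=0$,
it reduces to van der Waerden's purity theorem.

\begin{proposition}\label{P:rank}
Let $g\colon X\to Y$ be a birational morphism of normal arithmetic varieties.
Suppose $x\in X$ lies on no contracted divisor, and put $y:=g(x)$.
\begin{enumerate}
\item[(a)] We have $\VV(x)\sub\VV(y)$, and every element of
$\VV(y)\setminus\VV(x)$ has infinite order in $\Cl(\OO_{Y,y})$.
\item[(b)] We have $r(x)\leq r(y)$, with equality if and only if
$x\notin\Ex(g)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $R:=\OO_{Y,y}$ and $S:=\OO_{X,x}$, so that $R\sub S$ is a local inclusion of
rings with the same fraction field. Let $\eta$ be the generic point of a prime
divisor through $x$. By assumption $\eta\notin\Ex(g)$, so
$\OO_{X,\eta}=\OO_{Y,g(\eta)}$. As $g(\eta)$ specializes to $y$, this shows
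that $\VV(x)\sub\VV(y)$.

Let $v\in\VV(y)\setminus\VV(x)$, and suppose that $mv$, for some $m>0$, is the
divisor on $\Spec R$ of a rational function $a$. By \eqref{eq:krull}, this
function lies in the maximal ideal of $R$. On the other hand, $w(a)=0$ for all
$w\in\VV(x)$, so $a$ is a unit in $S$. This is impossible for a local
inclusion, which proves (a).

Forgetting the coefficients outside $\VV(x)$ gives a surjection
$\Cl(R)\to\Cl(S)$, so that $r(x)\leq r(y)$. If $x\notin\Ex(g)$, then $R=S$ and
the ranks agree. If $x\in\Ex(g)$, then $R\neq S$ by Lemma~\ref{L:zmt}, and so
$\VV(x)\neq\VV(y)$ by \eqref{eq:krull}. By (a), the kernel of our surjection
then contains an element of infinite order, and the inequality is strict.
\end{proof}

\subsection{The canonical factorization}\label{s:fact}
Let $f$ be a dominant endomorphism of a normal arithmetic variety $X$, and let
$Y$ be the normalization of the target in the function field of the source.
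Then $Y$ is a normal arithmetic variety, and $f$ factors as
\[
X\xrightarrow{\ g\ }Y\xrightarrow{\ h\ }X,
\]
with $g$ birational and $h$ finite and surjective. In particular,
$\Ex(f)=\Ex(g)$.

For a prime divisor $D$ on $X$, let $h^*D$ be the sum of the prime divisors
above $D$, each weighted by its ramification index. This defines a homomorphism
$h^*\colon\Cl(X)\to\Cl(Y)$. Its composition with the push-forward $h_*$ is
multiplication by the degree of $h$, and so $h^*$ is injective on $\Cl(X)_\Q$.

\begin{lemma}\label{L:insep}
If $f$ is generically radicial, then $h$ is injective, and $r(y)\leq r(h(y))$
for all $y\in Y$.
\end{lemma}
\begin{proof}
If $f$ is birational, then $h$ is an isomorphism. Otherwise, there is a power
$q$ of the characteristic such that the $q$-th power of any rational function
on $Y$ comes from $X$. By normality, the same holds for regular functions over
any affine open subset of $X$. Hence $h$ is a homeomorphism, and it matches the
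prime divisors through $y$ with those through $h(y)$. It follows that the
pull-back $\Cl(\OO_{X,h(y)})_\Q\to\Cl(\OO_{Y,y})_\Q$ is surjective.
\end{proof}

\section{Periodic points}

\begin{theorem}[Periodicity]\label{T:per}
Let $f$ be a generically radicial endomorphism of a normal arithmetic variety
$X$. If the forward orbit $x,f(x),f^2(x),\dots$ of a closed point $x$ meets no
contracted divisor, then $x$ is periodic and does not lie in $\Ex(f)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{L:orbit}, the orbit ends in a cycle $z_0,z_1,\dots,z_m=z_0$,
where $z_{i+1}=f(z_i)$. Write $f=h\circ g$ as in \S\ref{s:fact}. By
Proposition~\ref{P:rank} and Lemma~\ref{L:insep}, we have
\[
r(z_i)\leq r(g(z_i))\leq r(z_{i+1})
\]
for all $i<m$. Since $z_m=z_0$, all of these are equalities, and so no $z_i$
lies in $\Ex(g)=\Ex(f)$. By Lemma~\ref{L:zmt}, the point $z_i$ is then the only
point above $g(z_i)$, and since $h$ is injective, we get
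$f^{-1}(z_{i+1})=\{z_i\}$. The cycle is therefore its own preimage. As the
orbit of $x$ reaches it, $x$ must lie on it.
\end{proof}

\begin{theorem}\label{T:arith}
Let $f$ be a generically radicial endomorphism of an arithmetic variety $X$. If
$f$ contracts no divisor, then it is finite, surjective, and radicial. If it is
moreover birational, then it is an automorphism.
\end{theorem}
\begin{proof}
Assume first that $X$ is normal, and write $f=h\circ g$ as before. By
Theorem~\ref{T:per}, every closed point is periodic, and the closed set
$\Ex(g)$ contains no closed point. Hence $\Ex(g)$ is empty and $g$ is an open
immersion. Every closed point of $X$ is in the image of $f$, and $h$ is finite
and injective, so every closed point of $Y$ is in the image of $g$. Therefore
$g$ is an isomorphism. It follows that $f$ is finite, and that it is an
automorphism in the birational case.

For general $X$, the above applies to $\tilde f$, in view of \eqref{eq:norm}.
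Since $f\circ\nu=\nu\circ\tilde f$ is finite and $\nu$ is finite and
surjective, $f$ is proper and quasi-finite, whence finite. All closed points of
$\tilde X$ are periodic, and hence so are those of $X$. Thus $f$ permutes the
closed points, and induces isomorphisms between their finite residue fields.
In particular, the closed set $f(X)$ is all of $X$. It also follows that every
closed point of the fiber product of $f$ with itself lies on the diagonal. As
the diagonal is closed, it contains every point, which means that $f$ is
radicial.

Finally, suppose $f$ is birational (for this step in characteristic zero,
compare \cite[Lemma 2]{Kal}). For an affine open subset $U\sub X$, pull-back
gives a chain of finite, birational ring extensions
\[
\OO(U)\sub\OO(f^{-1}(U))\sub\OO(f^{-2}(U))\sub\cdots.
\]
All of them embed in the normalization of $\OO(U)$, which is a Noetherian
$\OO(U)$-module, and so the chain is eventually constant. Let $U$ run through a
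finite affine cover, and choose $n$ so that each chain is constant from the
$n$-th term on. Then $f$ is an isomorphism over each of the affine open subsets
$f^{-n}(U)$, and these cover $X$.
\end{proof}

The surjective half of the pigeonhole principle reduces to the injective half
by counting divisors.

\begin{proposition}\label{P:surj}
Let $f$ be a birational endomorphism of an arithmetic variety $X$. If its image
contains every point of codimension one, then it contracts no divisor.
\end{proposition}
\begin{proof}
Any preimage of a point of codimension one again has codimension one, since $f$
does not raise dimensions and fixes the generic point. Hence the image of each
iterate $f^n$ also contains all points of codimension one.

Suppose $\eta_0$ is the generic point of a contracted divisor, and choose
points $\eta_j$ with $f(\eta_{j+1})=\eta_j$. They have codimension one, and they
are distinct, because $j$ is the largest $i$ for which $f^i(\eta_j)$ has
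codimension one. Thus $f^n$ contracts at least $n$ prime divisors, and by
\eqref{eq:norm}, so does $\varphi:=\tilde f^n$.

Put $V:=\tilde X\setminus\Ex(\varphi)$ and $W:=\varphi(V)$, so that $V\cong W$
by Lemma~\ref{L:zmt}. Let $X^\circ$ be the normal locus of $X$, viewed as an
open subset of $\tilde X$. A point $\eta\in X^\circ$ of codimension one is of
the form $\varphi(\xi)$. Its local ring is a valuation ring, dominated by the
local ring of $\xi$ inside the same field, and so the two rings are equal.
Hence $\eta\in W$. By normality, we get
$\OO(W)^\times\sub\OO(X^\circ)^\times$, and \eqref{eq:exc} now gives
\[
n\leq\rk\OO(V)^\times+\rk\Cl(\tilde X)
\leq\rk\OO(X^\circ)^\times+\rk\Cl(\tilde X).
\]
The right hand side is finite by Theorem~\ref{T:fg} and does not depend on $n$,
a contradiction.
\end{proof}

\section{Miyanishi's conjecture}

We now return to varieties over an arbitrary field $k$.

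\begin{theorem}[Pigeonhole Principle]\label{T:php}
For a birational endomorphism $f$ of a variety $X$, the following are
equivalent:
\begin{enumerate}
\item[(a)] $f$ is an automorphism;
\item[(b)] $f$ contracts no divisor;
\item[(c)] the image of $f$ contains every point of codimension one.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (a) implies the other two. Since $f$ is an open immersion on some dense
open subset, the model $F$ in Lemma~\ref{L:model} can be taken to be
birational.

If (b) holds, then $Z:=\Ex(f)$ has codimension at least two, and we choose the
model so that $\Ex(F)=\ZZ$. If (c) holds, then the closure $Z$ of the
constructible set $X\setminus f(X)$ has codimension at least two. This time we
choose the model so that $\XX\setminus\ZZ\sub F(\XX)$, and apply
Proposition~\ref{P:surj}. In either case $F$ contracts no divisor. It is an
automorphism by Theorem~\ref{T:arith}, and hence so is its base change $f$.
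\end{proof}

\begin{theorem}[Miyanishi's conjecture]\label{T:miy}
Let $f$ be an endomorphism of a variety $X$ over an algebraically closed field
$k$, and suppose that it is injective on the $k$-points outside a proper closed
subset $Z$. Assume that $Z$ has codimension at least two, or that $f$ is
quasi-finite. If $k$ has characteristic zero, then $f$ is an automorphism. In
any characteristic, $f$ is a finite universal homeomorphism.
\end{theorem}
\begin{proof}
Put $V:=X\setminus Z$. The diagonal in the fiber product of $f|_V$ with itself
is closed and contains all $k$-points, so $f|_V$ is radicial. In particular,
$f$ is generically radicial and $\Ex(f)\sub Z$. Under either assumption,
therefore, $f$ contracts no divisor.

In characteristic zero, $f$ is birational and Theorem~\ref{T:php} applies. In
general, Lemma~\ref{L:model} gives a model that is generically radicial and
contracts no divisor. It is finite, surjective, and radicial by
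Theorem~\ref{T:arith}, and these properties are stable under base change.
\end{proof}

Theorem~\ref{T:per} also has something to say when $f$ does contract divisors.

\begin{corollary}[Purity]\label{C:purity}
Let $f$ be a birational endomorphism of a normal variety $X$. Let $Z$ be a
closed subset with $f(Z)\sub Z$ that meets no contracted divisor. Then
$f^{-1}(Z)=Z$, and $f$ is an isomorphism over a neighborhood of $Z$. In
particular, a closed point of $\Ex(f)$ that is fixed by $f$ lies on a
contracted divisor.
\end{corollary}
\begin{proof}
Write $\Ex(f)=D\cup E$, where $D$ is the union of the contracted divisors and
$E$ is closed of codimension at least two. Choose a normal model, with $F$
birational, that preserves this equality as well as the relations
$f(Z)\sub Z$ and $Z\cap D=\emptyset$. Then $\ZZ$ meets no divisor contracted
by $F$.

By Theorem~\ref{T:per}, the closed points of $\ZZ$ lie outside $\Ex(F)$ and are
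permuted by $F$. The open set $W:=F(\XX\setminus\Ex(F))$ therefore contains all
of them, and so it contains $\ZZ$. By Lemma~\ref{L:zmt}, $F$ is an isomorphism
over $W$. In particular, each closed point of $\ZZ$ has just one preimage, and
this lies in $\ZZ$. So the closed sets $F^{-1}(\ZZ)$ and $\ZZ$ have the same
closed points, and are equal. Now base change to $k$.
\end{proof}

\begin{example}\label{E:sharp}
Theorem~\ref{T:php} fails for non-separated schemes, as Kaliman \cite{Kal}
observed: on the plane with a doubled origin, send both origins to the same
one. Nor can we expect finiteness in higher degree merely because no divisor is
contracted. Consider the endomorphism
\[
(x,y,z)\mapsto(x,\ yz,\ y+xz)
\]
of $\mathbb A^3$. Its fiber over $(a,b,c)$ is given by $x=a$, $y=c-az$, and
$az^2-cz+b=0$. So it has degree two, and its exceptional locus is the $z$-axis,
which passes through the fixed point $0$.
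\end{example}

\section{Proper endomorphisms}

In view of the last example, we need a stronger hypothesis in higher degree.
Let us say that a dominant endomorphism $f$ is \emph{finite in codimension one}
if it is finite over the complement of a closed subset $S$ of codimension at
least two. This property passes to $\tilde f$. It also passes to the iterate
$f^n$, which is finite outside the closure of
$S\cup f(S)\cup\dots\cup f^{n-1}(S)$.

In the next two lemmas, $X$ is a normal arithmetic variety, $f$ is an
endomorphism that is finite in codimension one, and $f=h\circ g$ is its
canonical factorization through $Y$.

\begin{lemma}\label{L:samediv}
The morphism $g$ contracts no divisor, and it identifies the prime divisors of
$X$ with those of $Y$. Under the resulting identification $\Cl(X)=\Cl(Y)$, the
pull-back $h^*$ is an automorphism of $\Cl(X)_\Q$.
\end{lemma}
\begin{proof}
Put $W:=Y\setminus h^{-1}(S)$ and $V:=g^{-1}(W)$. The morphism $V\to W$ is
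finite and birational, whence an isomorphism. The complement of $W$ has
codimension at least two, so $\Cl(V)=\Cl(Y)$, and every unit on $V$ extends to
a unit on $Y$, and hence to one on $X$. The first map in \eqref{eq:exc} is
therefore zero. If $s$ is the number of prime divisors in $X\setminus V$, we
get
\[
\rk\Cl(X)=s+\rk\Cl(Y).
\]
But $h^*$ embeds $\Cl(X)_\Q$ in $\Cl(Y)_\Q$. As the ranks are finite, $s=0$ and
this embedding is onto.
\end{proof}

\begin{lemma}\label{L:affine}
Let $x,z\in X$ satisfy $f(x)=f(z)=z$. If $x$ and $z$ have a common affine
neighborhood $U$, then $x\notin\Ex(f)$.
\end{lemma}
\begin{proof}
We use the identifications of Lemma~\ref{L:samediv}, by which
Proposition~\ref{P:rank} applies to $g$ at every point. Let $P\sub\Cl(X)_\Q$ be
the subspace spanned by the prime divisors not in $\VV(z)$. If $D$ is such a
divisor, then no component of $h^*D$ meets $h^{-1}(z)$. In particular, no
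component lies in $\VV(g(z))$, and so none lies in its subset $\VV(z)$. Hence
$h^*P\sub P$. As $h^*$ is injective and $P$ has finite dimension, $h^*P=P$.

Put $y:=g(x)$, a point of $h^{-1}(z)$. We have just seen that $P=h^*P$ is
spanned by classes of divisors on $Y$ that miss $y$. Therefore $P$ maps to zero
in $\Cl(\OO_{Y,y})_\Q$.

Now let $H$ be a prime divisor of $X$ disjoint from $U$. It misses $z$, so its
class lies in $P$, and hence has finite order in $\Cl(\OO_{Y,y})$. It also
misses $x$, so Proposition~\ref{P:rank}(a) shows that $H\notin\VV(y)$. In other
words, every element of $\VV(y)$, viewed as a divisor on $X$, meets $U$. By
\eqref{eq:krull},
\[
\OO(U)\sub\OO_{Y,y}\sub\OO_{X,x}.
\]
Since the second inclusion is local, an element of $\OO(U)$ that does not
vanish at $x$ is a unit in $\OO_{Y,y}$. As $U$ is affine, inverting all these
elements yields $\OO_{X,x}$. Hence $\OO_{Y,y}=\OO_{X,x}$, and we conclude by
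Lemma~\ref{L:zmt}.
\end{proof}

\begin{proposition}\label{P:nondense}
If an endomorphism $f$ of a variety $X$ is finite in codimension one, then the
union of the $\Ex(f^n)$, for $n\geq1$, is not dense in $X$.
\end{proposition}
\begin{proof}
By \eqref{eq:norm}, we may assume that $X$ is normal. It is then enough to
prove the assertion for a normal model that is finite in codimension one,
because exceptional loci commute with base change and a non-empty open subset
of the model meets the generic fiber. So let $X$ be a normal arithmetic
variety, and cover it by non-empty affine open subsets $U_1,\dots,U_t$. We
claim that their intersection is disjoint from every $\Ex(f^n)$.

If not, then some closed point $x\in\Ex(f^n)$ lies in all the $U_i$. By
Lemma~\ref{L:orbit}, there is an $N\geq n$ such that $z:=f^N(x)$ is fixed by
$f^N$. One of the $U_i$ contains $z$, and it also contains $x$. By
Lemma~\ref{L:affine} applied to $f^N$, we get $x\notin\Ex(f^N)$. This
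contradicts $\Ex(f^n)\sub\Ex(f^N)$.
\end{proof}

\begin{theorem}[Finiteness]\label{T:finite}
Every proper, surjective endomorphism of a variety is finite. In particular,
every surjective endomorphism of a complete variety is finite.
\end{theorem}
\begin{proof}
Let $f\colon X\to X$ be proper and surjective. We induct on $d:=\dim X$, the
case $d=0$ being trivial. The set $\Ex(f)$ has dimension less than $d$, and all
fibers of $\Ex(f)\to f(\Ex(f))$ have positive dimension. Hence the closed set
$f(\Ex(f))$ has codimension at least two. Over its complement, $f$ is proper
and quasi-finite, so $f$ is finite in codimension one.

Call an irreducible closed curve in $X$ \emph{collapsing} if some iterate of
$f$ maps it to a point. It suffices to show that there are no collapsing
curves, for then $f$ is quasi-finite, whence finite. Suppose there are some,
and let $B$ be the closure of their union. By Proposition~\ref{P:nondense}, we
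have $\dim B<d$. Each irreducible component of $B$ contains a collapsing curve,
since otherwise all of these curves would lie in the other components.

Let $C$ be a collapsing curve. By surjectivity, the fiber over its generic
point is non-empty. The closure in $X$ of a closed point of that fiber is a
curve $C'$, and $f(C')=C$ by properness. As $C'$ is again collapsing and $f$ is
closed, this proves that $B\sub f(B)$.

So each component of $B$ lies in the image of some component. There are only
finitely many components, and therefore $B'\sub f^m(B')$ for some component
$B'$ and some $m\geq1$. The set $f^m(B')$ is closed and irreducible, of
dimension at most $\dim B'$, so it equals $B'$. Thus $f^m$ restricts to a
proper, surjective endomorphism of the variety $B'$. By induction this
restriction is finite, and so are all its iterates. But $B'$ contains a
collapsing curve, a contradiction.
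\end{proof}

\begin{corollary}\label{C:rel}
If $X$ is a proper scheme over an arbitrary scheme $T$, then every surjective
$T$-endomorphism $f$ of $X$ is finite.
\end{corollary}
\begin{proof}
Since $f$ is proper, we only have to show that it is quasi-finite, and for this
we may assume that $T$ is the spectrum of a field. Being closed and surjective,
$f$ permutes the irreducible components of $X$. Some iterate then maps each
reduced component onto itself, and is finite on it by Theorem~\ref{T:finite}.
This iterate is quasi-finite, and hence so is $f$.
\end{proof}

A point of an algebraic space need not have an affine neighborhood, so the
proof of Proposition~\ref{P:nondense} does not extend to algebraic spaces.
Neither does the theorem.

\begin{example}[A Moishezon threefold]\label{E:moish}
Let $\Lambda$ be a maximal order in an indefinite quaternion division algebra
over $\Q$, viewed inside the real $2\times2$ matrices. Let $\Gamma$ be a
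torsion-free subgroup of finite index in its group of units of norm one. The
quotient $B$ of the upper half plane $\mathbb H$ by $\Gamma$ is a compact curve
of genus at least two. Let $\lambda\in\Lambda$ and
$\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ act
on $\mathbb H\times\C^2$ by
\[
\lambda\cdot(\tau,v):=\Bigl(\tau,\ v+\lambda\binom{\tau}{1}\Bigr)
\qquad\text{and}\qquad
\gamma\cdot(\tau,v):=\Bigl(\gamma\tau,\ \frac{v}{c\tau+d}\Bigr).
\]
The quotient is a smooth projective threefold $\mathcal A$, the classical
family of Abelian surfaces over the Shimura curve $B$ (see \cite{KS}).

By the second formula, a neighborhood of the zero section
$\Sigma\sub\mathcal A$ is isomorphic to a neighborhood of the zero section of
$L\oplus L$, where $L$ is the line bundle on $B$ with factor of automorphy
$(c\tau+d)^{-1}$. The square of $L$ is the tangent bundle of $B$, so $L$ has
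negative degree. By Grauert \cite{Gra}, the zero section of a negative vector
bundle can be contracted to a point. We thus obtain a normal, compact complex
space $X$ and a holomorphic map $\pi\colon\mathcal A\to X$, with
$\pi_*\OO_{\mathcal A}=\OO_X$, that contracts $\Sigma$ to a point $p$ and is an
isomorphism elsewhere. The space $X$ is Moishezon, and hence it is a proper
algebraic space by \cite{Art}.

Multiplication by two on $\mathcal A$ is surjective and preserves $\Sigma$, so
it descends to a surjective endomorphism $f$ of $X$. Its kernel is an \'etale
cover of $B$ of degree $16$, and so has a component disjoint from $\Sigma$. The
image of this component in $X$ is a curve, which $f$ maps to $p$. Hence $f$ is
not finite.
\end{example}

\begin{remark}
The threefold in this example is singular at $p$, and I do not know whether a
compact complex manifold can have a surjective endomorphism that is not finite.
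Our arguments also leave open whether Theorem~\ref{T:php} holds for separated
algebraic spaces.
\end{remark}

\end{document}
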